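\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restated}{Theorem}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\pP}{\widetilde{\mathrm{Pr}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dep}{\mathrm{Dep}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Coloring $2$-Colorable Hypergraphs of Every Constant Uniformity\\
with $O(n^{6/7})$ Colors in Time $2^{n^{o(1)}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of coloring a $k$-uniform hypergraph on $n$ vertices that is promised to be $2$-colorable, where $k$ is an arbitrary constant. Since 1996 the best guarantee for $k\ge 4$ has been about $n^{1-1/k}$ colors, which approaches the trivial bound as $k$ grows. We show that in subexponential time the exponent need not depend on $k$. Our results hold for every constant $k$.
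\begin{itemize}
\item A deterministic algorithm running in time $2^{n^{o(1)}}$ colors any $2$-colorable $k$-uniform hypergraph with $O(n^{6/7})$ colors.
\item In the same time, a $q$-colorable $k$-uniform hypergraph can be colored with $O(n^{1-1/(6q-5)})$ colors. An independent set of $\Omega(n^{1/(6q-5)})$ vertices can be found even if the promised coloring omits a small constant fraction of the vertices.
\item Consequently, for $\theta>6/7$ there is no constant uniformity at which coloring $2$-colorable hypergraphs with $n^{\theta}$ colors is NP-hard, unless $\mathrm{NP}\subseteq\bigcap_{\beta>0}\mathrm{DTIME}(2^{n^\beta})$.
\end{itemize}
The algorithm rounds a sum-of-squares relaxation of level $n^{o(1)}$. Its analysis rests on a decoupling theorem: if a distribution on hyperedges satisfies a Brascamp--Lieb type inequality with exponent $5/6$, then conditioning on $n^{o(1)}$ vertices makes the colors within a typical hyperedge nearly independent, whatever the uniformity. We prove this by growing trees of hyperedges and dividing their leaves, by a branching random walk, into two groups that each reveal little about the root. This turns a $k$-ary correlation into a two-query local decoder.
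\end{abstract}

\section{Introduction}

In a $k$-uniform hypergraph $G=(V,E)$, each hyperedge is a set of $k$ vertices. A set of vertices is \emph{independent} if no hyperedge lies inside it, and $G$ is \emph{$q$-colorable} if $V$ can be partitioned into $q$ independent sets. Following \cite{DKPS10}, we also consider a weaker promise: $G$ is \emph{$\eps$-almost $q$-colorable} if some $q$ independent sets cover all but an $\eps$ fraction of $V$. We write $n=|V|$, and treat $k$ and $q$ as constants.

For every $k\ge3$ it is NP-hard to decide $2$-colorability. One therefore asks how few colors an algorithm can use when a $2$-coloring is promised to exist. Alon, Kelsen, Mahajan and Ramesh~\cite{AKMR96} and Chen and Frieze~\cite{CF96} achieved about $n^{1-1/k}$ colors in polynomial time. To our knowledge this has not been improved for any $k\ge4$. Bhattiprolu, Guruswami and Lee~\cite{BGL15} stress that the bound becomes trivial as $k$ grows, and for that reason turn to stronger promises. A moderate amount of extra time does not obviously help: exhaustive search on blocks of $n^\beta$ vertices takes time $2^{O(n^\beta)}$ and gives only $O(n^{1-\beta})$ colors.

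This leaves open whether the loss is inherent. \emph{Is there, for every $\eps>0$, a constant $k$ for which coloring $2$-colorable $k$-uniform hypergraphs with $n^{1-\eps}$ colors is NP-hard?} Hardness of this strength is known when the chromatic number is unbounded~\cite{KS03}. Our first result shows that, in subexponential time, the exponent stays bounded away from $1$.

\begin{theorem}\label{thm-two}
For every constant $k$ there is a deterministic algorithm that runs in time $2^{n^{o(1)}}$ and colors any $2$-colorable $k$-uniform hypergraph on $n$ vertices with $O(n^{6/7})$ colors.
\end{theorem}

This is the case $q=2$ of the next theorem, which also covers almost colorable hypergraphs.

\begin{theorem}\label{thm-general}
For all constants $k,q\ge2$ there is an $\eps=\eps(k,q)>0$ such that both of the following can be done deterministically in time $2^{n^{o(1)}}$ on a $k$-uniform hypergraph $G$ with $n$ vertices.
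\begin{enumerate}
\item If $G$ is $\eps$-almost $q$-colorable, find an independent set of $\Omega(n^{1/(6q-5)})$ vertices.
\item If $G$ is $q$-colorable, color it with $O(n^{1-1/(6q-5)})$ colors.
\end{enumerate}
\end{theorem}

A running time of $2^{n^{o(1)}}$ is preserved by polynomial-time reductions. The answer to the question above is therefore negative, provided only that some problem in NP needs time $2^{n^\beta}$ for some $\beta>0$.

\begin{corollary}\label{cor-barrier}
Let $k,q\ge 2$ and $\theta>1-1/(6q-5)$ be constants. Unless $\mathrm{NP}\subseteq\bigcap_{\beta>0}\mathrm{DTIME}(2^{n^\beta})$, it is not NP-hard to color $q$-colorable $k$-uniform hypergraphs with $n^\theta$ colors.
\end{corollary}

Theorem~\ref{thm-two} uses polynomially fewer colors than \cite{AKMR96,CF96} for every $k\ge8$. Its running time is not polynomial, and the hidden constants and the $o(1)$ term depend on $k$. We do not know whether an exponent independent of $k$ can be achieved in polynomial time, and we do not claim that $6/7$ is optimal.

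\subsection{Problem Definition}

Hardness results in this area are commonly proved through a gap problem, so we record what our algorithm says about it.

\medskip\noindent
{\sc GapColor}$_\eps(k,q,Q)$: The input is a $k$-uniform hypergraph $G$ on $n$ vertices, promised to fall in one of two cases. The task is to tell which.
\begin{itemize}
\item YES Case: $G$ is $\eps$-almost $q$-colorable.
\item NO Case: Every independent set of $G$ has fewer than $n/Q$ vertices.
\end{itemize}
Exact colorability is the case $\eps=0$. In the NO Case the chromatic number exceeds $Q$.

\subsubsection*{Our Results}

\begin{restated}[Theorem~\ref{thm-general}, gap version]
For all $k,q\ge2$ there is an $\eps>0$ such that, for every $\theta>1-1/(6q-5)$ and every $\beta>0$, the problem {\sc GapColor}$_\eps(k,q,n^\theta)$ can be solved in time $2^{O(n^\beta)}$.
\end{restated}

\subsection{Previous Work}

Algorithmic progress after \cite{AKMR96,CF96} has concerned either $k=3$ or stronger promises. For $2$-colorable $3$-uniform hypergraphs, Krivelevich, Nathaniel and Sudakov~\cite{KNS01} obtained $\widetilde O(n^{1/5})$ colors. Chlamtac and Singh~\cite{CS08} used semidefinite hierarchies to find $n^{\Omega(\gamma^2)}$ independent vertices in a $3$-uniform hypergraph that has an independent set of $\gamma n$ vertices. For large $k$, the algorithm of \cite{BGL15} uses $n^{O(\ell^2/k)}$ colors if there is a $2$-coloring of discrepancy $\ell\ll\sqrt k$. Trade-offs between running time and number of colors have been studied mainly for graphs~\cite{AG11,BCLNN19}. For instance, Guruswami and Jain~\cite{GJ24} color $3$-colorable graphs with $O(n^\eps)$ colors in time $\exp(\widetilde O(n^{1-3\eps}))$.

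On the hardness side, coloring a $2$-colorable hypergraph with constantly many colors was shown NP-hard by Guruswami, H\aa stad and Sudan~\cite{GHS02} for $k\ge4$, and by Dinur, Regev and Smyth~\cite{DRS05} for $k=3$. Khot and Saket~\cite{KS17} proved quasi-NP-hardness with $2^{(\log n)^{\Omega(1)}}$ colors for $k=12$, and Varma~\cite{Var15} lowered the uniformity to $8$. For $k=3$, Bhangale, Krishna Priya and Rubin-Toles~\cite{BKR26} recently obtained quasi-NP-hardness with $(\log n)^{\Omega(1)}$ colors. Corollary~\ref{cor-barrier} limits what polynomial-time reductions can gain by increasing the uniformity.

Rounding a hierarchy by conditioning is due to Barak, Raghavendra and Steurer~\cite{BRS11}, Guruswami and Sinop~\cite{GS11}, and Raghavendra and Tan~\cite{RT12}. For $k$-ary constraints it is known to succeed on dense instances, at a level polynomial in the inverse density~\cite{MR17}, and on high-dimensional expanders and other ``splittable'' instances~\cite{AJT19}. The instances we meet have polynomially small density and need not be splittable.

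\subsection{Overview of Techniques}

Take $q=2$, let $t=n^{1/7}$, and solve a sum-of-squares relaxation. Consider the minimal sets of at most $k$ vertices that are almost never entirely of color $1$. If there are few of them, random sampling gives an independent set of size about $t$. Otherwise, for some $j\le k$, they form a $j$-uniform hypergraph of density at least about $t^{-j}$.

\subsubsection*{Passing to a Diffuse Hypergraph}

We restrict this hypergraph to the box $V_1\times\dots\times V_j$ that maximizes the number of hyperedges divided by $\prod_i|V_i|^{5/6}$. One side of the box still has $\Omega(n/t^6)$ vertices, whatever $j$ is. By maximality no sub-box is much denser, and we call such a hypergraph \emph{diffuse}. This is a combinatorial form of a Brascamp--Lieb inequality, and is closely related to subadditivity of entropy~\cite{CC09} and entropic independence~\cite{AJKPV22}. Localizing first and then spending subexponential time is in the spirit of Arora, Barak and Steurer~\cite{ABS15}.

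Suppose that conditioning makes the colors within a typical hyperedge of the box independent. Then a constant fraction of the largest side must have color $2$ with probability close to $1$, and those vertices form an independent set.

\subsubsection*{Decoupling}

The main work is to show that conditioning on $n^{o(1)}$ vertices is enough. A useful example is the set of solutions of $a_1+\dots+a_j=0$ in a group $\mathbb F_2^m$ of order $n$, which is diffuse for $j\ge6$. Any $j-1$ vertices determine the last one, so there is no expansion to exploit directly. However, if $a_2,\dots,a_j$ are split into two nonempty groups, each group alone is independent of $a_1$. A correlation along hyperedges thus gives a smooth two-query decoder for the color of $a_1$, and two-query codes carry only logarithmically many bits~\cite{KdW04}.

In a general diffuse hypergraph each group may reveal $\Theta(\log n)$ bits about $a_1$. We therefore expand the vertices repeatedly into fresh hyperedges, and split the leaves of the resulting tree. Each node receives a height, equal to the height of its parent plus a random sign, and a leaf goes left or right according to the sign of its height. A weighted sum, over all starting heights, of the information revealed by the two groups contracts by a factor $0.98$ per expansion, on average over the coordinates. This factor does not depend on $j$, which is why the final exponent does not.

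Two further ideas are borrowed. Chaining local checks and finishing with a matrix concentration inequality is the method of the lower bounds for locally decodable and correctable codes in \cite{AGKM23,KM24}. Replacing one function at a time by its dual function is standard in additive combinatorics, see \cite{Man21}.

\medskip\noindent
{\bf Organization of Paper.} Section~\ref{sec-prelim} lists the tools we use. Section~\ref{sec-decouple} proves the decoupling theorem, and Section~\ref{sec-alg} derives the results above from it. Appendix~\ref{sec-app} proves a standard lemma on conditioning.

\section{Preliminaries}\label{sec-prelim}

Fix a finite alphabet $\Sigma$ and a set $V$ of $n$ vertices. For $x\in\Sigma^V$ and a set or tuple $W$ of vertices, $x_W$ denotes the corresponding tuple of values. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the operator norm for matrices.

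\subsection{Pseudo-Expectations}

A function $f:\Sigma^V\to\mathbb R$ has \emph{degree} at most $d$ if it is a sum of functions that each depend on at most $d$ coordinates.

\begin{definition}
A \emph{pseudo-expectation of level $d$} is a linear functional $\pE$ on the functions of degree at most $2d$ such that $\pE[1]=1$, and $\pE[f^2]\ge0$ whenever $f$ has degree at most $d$. We write $\pP[\mathcal A]$ for $\pE[\one\{\mathcal A\}]$.
\end{definition}

These are the feasible solutions of the sum-of-squares hierarchy~\cite{Las01}. We use four standard facts.
\begin{enumerate}
\item[(P1)] For $|W|\le d$, the numbers $\pP[x_W=\alpha]$ form a probability distribution, called the \emph{law} of $x_W$.
\item[(P2)] If $|W|\le d$ and $\pP[x_W=\alpha]>0$, then $\pE_\alpha[f]:=\pE[f\cdot\one\{x_W=\alpha\}]/\pP[x_W=\alpha]$ is a pseudo-expectation of level $d-|W|$. For $f$ of degree at most $d-|W|$ we have $\pE[f]=\E_\alpha\pE_\alpha[f]$. Here and below, a random $\alpha$ is drawn from the law of $x_W$.
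\item[(P3)] If $f,g$ have degree at most $d$, then $\pE[fg]^2\le\pE[f^2]\,\pE[g^2]$. If $u,v$ are vectors of such functions and $B$ is a real matrix, then $\pE\langle u,Bv\rangle\le\frac12\|B\|(\pE\|u\|^2+\pE\|v\|^2)$.
\item[(P4)] Given a constant $\eps>0$ and a rational function $f$ of degree at most $2d$ with description length $n^{O(d)}$, one can compute in time $n^{O(d)}$ a rational pseudo-expectation of level $d$ with $\pE[f]\le\min_xf(x)+\eps$.
\end{enumerate}
In (P4), ``rational'' means having rational values. We impose no constraint other than positivity. The feasible region is therefore bounded and contains a ball of radius $2^{-n^{O(d)}}$ around the uniform distribution, and the ellipsoid method applies~\cite{GLS88}.

\subsection{Useful Results}

Let $\cW$ be a distribution on $\ell$-tuples of vertices, and draw $w_1,\dots,w_N$ independently from it. Let $\Dep_N(\pE,\cW)$ be the expected total variation distance between the law of $(x_{w_1},\dots,x_{w_N})$ and the product of the laws of $x_{w_1},\dots,x_{w_N}$. This quantity does not increase when $\cW$ is replaced by its marginal on some of the $\ell$ positions. The following is a form of the correlation rounding lemma of \cite{RT12,MR17}. It is proved in Appendix~\ref{sec-app}.

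\begin{lemma}\label{lem-pin}
Let $M,N\ge1$ be integers and let $\pE$ have level at least $(M+N)\ell$. There is a set $W$ of at most $M\ell$ vertices such that conditioning on $x_W=\alpha$ gives
\[
\E_\alpha\Dep_N(\pE_\alpha,\cW)\le N\sqrt{\ell\ln|\Sigma|/M}.
\]
\end{lemma}

The next statement is the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro15}, combined with symmetrization.

\begin{theorem}\label{thm-khin}
Let $P_1,\dots,P_N$ be real matrices of the same size, with at most $m$ rows, at most $m$ columns, and norm at most $\Delta$. Let $\eta_1,\dots,\eta_N$ be independent random variables in $[-1,1]$ of mean zero. Then
$\E\|\sum_l\eta_lP_l\|\le2\Delta\sqrt{2N\ln(2m)}$.
\end{theorem}

\section{Decoupling in Diffuse Hypergraphs}\label{sec-decouple}

\begin{definition}
Let $V_1,\dots,V_j\subseteq V$ be nonempty sets, not necessarily disjoint. A probability distribution $\mu$ on $V_1\times\dots\times V_j$ is \emph{diffuse} if
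\[
\mu(A_1\times\dots\times A_j)\le\prod_{i=1}^j\left(\frac{|A_i|}{|V_i|}\right)^{5/6}
\qquad\text{for all }A_1\subseteq V_1,\dots,A_j\subseteq V_j.
\]
We write $\mu_i$ for the marginal of $\mu$ on coordinate $i$.
\end{definition}

For a tuple $e=(a_1,\dots,a_j)$, let $\TV(\pE,e)$ be the total variation distance between the law of $x_e$ and the product of the laws of $x_{a_1},\dots,x_{a_j}$. This section proves the following.

\begin{theorem}[Decoupling]\label{thm-decouple}
Fix $k$, $\Sigma$ and $\beta,\delta\in(0,1)$, and let $n$ be sufficiently large. Let $\mu$ be a diffuse distribution on $j$-tuples, $2\le j\le k$, and let $\pE$ have level at least $2n^\beta$. There is a set $W$ of at most $n^\beta$ vertices such that conditioning on $x_W=\alpha$ gives
\[
\E_\alpha\ \E_{e\sim\mu}\ \TV(\pE_\alpha,e)\le\delta.
\]
\end{theorem}

All implied constants in this section, and all thresholds for $n$ being large, are independent of $\mu$ and $\pE$.

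\subsection{Properties of Diffuse Distributions}

Every marginal of a diffuse distribution is diffuse, as one sees by taking $A_i=V_i$ in the other coordinates. The first lemma finds a diffuse distribution inside any dense relation.

\begin{lemma}\label{lem-box}
Let $\Omega\subseteq U^j$ have $p|U|^j>0$ elements. There are $V_1,\dots,V_j\subseteq U$ such that the uniform distribution on $\Omega\cap(V_1\times\dots\times V_j)$ is diffuse and $\max_i|V_i|\ge p^{6/j}|U|$.
\end{lemma}

\begin{proof}
Choose nonempty sets $V_i$ that maximize $|\Omega\cap\prod_iV_i|/\prod_i|V_i|^{5/6}$. Comparing with a sub-box gives the defining inequality. The maximum is at most $\prod_i|V_i|^{1/6}$. It is also at least $p|U|^{j/6}$, the value of the box $U^j$.
\end{proof}

\begin{lemma}\label{lem-BL}
Let $\mu$ be diffuse on $V_1\times\dots\times V_j$.
\begin{enumerate}
\item For every $a\in V_i$ we have $\mu_i(a)\ge 5/(6|V_i|)\ge1/(2n)$.
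\item If the functions $g_i:V_i\to[0,\infty)$ satisfy $\E_{\mu_i}g_i\le1$, then
$\E_{e\sim\mu}\prod_ig_i(a_i)^{5/6}\le(3\log_2n+9)^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $A_i=V_i\setminus\{a\}$ gives $1-\mu_i(a)\le(1-1/|V_i|)^{5/6}\le1-5/(6|V_i|)$. This is the first part, and it implies $g_i\le2n$.

Let $A_{i,0}=V_i$, and let $A_{i,l}=\{g_i>2^{l-1}\}$ for $1\le l\le\lceil\log_2(2n)\rceil$. Then $g_i^{5/6}\le\sum_l2^{5l/6}\one_{A_{i,l}}$. By the first part and Markov's inequality,
$|A_{i,l}|/|V_i|\le\frac65\mu_i(A_{i,l})\le3\cdot2^{-l}$.
Expand the product over $i$. There are at most $(\log_2n+3)^j$ terms, and since $\mu$ is diffuse each has expectation at most $3^j$.
\end{proof}

\subsection{Trees and Their Leakage}\label{sec-trees}

In Sections \ref{sec-trees}--\ref{sec-twoquery} we fix a diffuse distribution $\mu$ on $j$-tuples, where $2\le j\le k$. We also fix a constant $T$, and put $\ell=k^{T+1}$.

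\medskip\noindent
{\bf Shapes and trees.} A \emph{shape of type $i\in[j]$} is either a single leaf, or a root with $j-1$ subtrees $(\tau_h)_{h\ne i}$, where $\tau_h$ is a shape of type $h$. A shape of depth at most $T+1$ has at most $\ell$ leaves.

For a shape $\tau$ of type $i$ and a vertex $a\in V_i$, a random \emph{$\tau$-tree rooted at $a$} places a vertex at each node of $\tau$ as follows. The root receives $a$. If $\tau$ is not a leaf, draw $(a_1,\dots,a_j)$ from $\mu$ conditioned on $a_i=a$. Then, independently for each $h\ne i$, draw a $\tau_h$-tree rooted at $a_h$. When no root is specified, $a$ is drawn from $\mu_i$.

\medskip\noindent
{\bf Configurations.} Let $\vec\tau=(\tau_1,\dots,\tau_j)$, where $\tau_i$ has type $i$. A random \emph{configuration} for $\vec\tau$ consists of a tuple $e=(a_1,\dots,a_j)\sim\mu$ and, independently for each $i$, a $\tau_i$-tree $z_i$ rooted at $a_i$.

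Let $\tau_i^*$ be the shape of type $i$ with subtrees $(\tau_h)_{h\ne i}$. The tuple $e$ and the trees $(z_h)_{h\ne i}$ together form a $\tau_i^*$-tree rooted at $a_i$, which we call $z_i^*$. Given $a_i$, the trees $z_i$ and $z_i^*$ are independent, and each is a random tree of its shape rooted at $a_i$.

\medskip\noindent
{\bf Leakage.} Let $z$ be a random $\tau$-tree, where $\tau$ has type $i$. For a set $A$ of leaves of $\tau$, let $z[A]$ be the tuple of vertices at those leaves. For $y$ in the support of $z[A]$, define
\[
r_A(a,y)=\frac{\Pr[z[A]=y\mid\mathrm{root}(z)=a]}{\Pr[z[A]=y]},
\qquad
\iota_A(z)=\max\big\{0,\ \ln r_A(\mathrm{root}(z),z[A])\big\}.
\]
For each $y$ we have $\E_{a\sim\mu_i}r_A(a,y)=1$. Hence $0\le\iota_A\le\ln(2n)$ by Lemma~\ref{lem-BL}. Also $\iota_\emptyset=0$.

Given sets $A_h$ of leaves of $\tau_h$ for $h\in[j]$, write $A_i^*=\bigcup_{h\ne i}A_h$. This is a set of leaves of $\tau_i^*$.

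\begin{lemma}\label{lem-pointwise}
Let the shapes in $\vec\tau$ have depth at most $T$. With probability $1-o(1)$, a random configuration satisfies, for all choices of $A_1,\dots,A_j$,
\begin{equation}\label{eq-pointwise}
\sum_i\max\big\{\iota_{A_i}(z_i),\ \iota_{A_i^*}(z_i^*)\big\}\le\frac65\sum_i\iota_{A_i}(z_i)+O(\log\log n).
\end{equation}
\end{lemma}

\begin{proof}
There are $O(1)$ choices of the sets, so we may fix one. Let $y_i=z_i[A_i]$, let $\nu_i$ be its distribution, and put $y=(y_1,\dots,y_j)$. Note that $z_i^*[A_i^*]=y_{-i}:=(y_h)_{h\ne i}$. The pair $(e,y)$ has probability mass function
\[
\mu(e)\prod_i\nu_i(y_i)\,r_{A_i}(a_i,y_i).
\]
For $y$ in the support of $\prod_i\nu_i$, define
\[
g_i^y(a)=\tfrac13\big(1+r_{A_i}(a,y_i)+r_{A_i^*}(a,y_{-i})\big),
\]
where the last term is taken to be $1$ if $y_{-i}$ has probability zero. Then $\E_{\mu_i}g_i^y=1$. Let
\[
Z=\prod_i\frac{g_i^y(a_i)^{5/6}}{r_{A_i}(a_i,y_i)}.
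\]
By Lemma~\ref{lem-BL},
\[
\E[Z]\le\sum_y\Big(\prod_i\nu_i(y_i)\Big)\E_{e\sim\mu}\prod_ig_i^y(a_i)^{5/6}\le(3\log_2n+9)^k.
\]
So $\ln Z\le O(\log\log n)$ with probability at least $1-1/\ln n$. This gives \eqref{eq-pointwise}, because
$\ln g_i^y(a_i)\ge\max\{\iota_{A_i}(z_i),\iota_{A_i^*}(z_i^*)\}-\ln3$ and $\ln r_{A_i}(a_i,y_i)\le\iota_{A_i}(z_i)$.
\end{proof}

\noindent
{\bf Splitting the leaves.} For $m\in\mathbb Z$, a random \emph{split of $\tau$ at height $m$} is formed as follows. The root has height $m$. Every other node has the height of its parent plus an independent uniform element of $\{-1,1\}$. A leaf is \emph{left} if its height is at most $0$, and \emph{right} otherwise.

For a fixed $\tau$-tree $z$, let $L_m(z)$ be the expectation of $\iota_A(z)$ when $A$ is the set of left leaves. Define $R_m(z)$ likewise using the right leaves. With $\lambda=5/2$, the \emph{potential} of $z$ is
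\[
D(z)=\sum_{m\in\mathbb Z}\big(\lambda^mL_m(z)+\lambda^{-m}R_m(z)\big).
\]
If $\tau$ has depth at most $s$, then $L_m=0$ for $m>s$ and $R_m=0$ for $m\le-s$. So the sum converges. If $\tau$ is a single leaf and $n$ is large, then
\begin{equation}\label{eq-leaf}
D(z)\le\Big(\sum_{m\le0}\lambda^m+\sum_{m\ge1}\lambda^{-m}\Big)\ln(2n)=\tfrac73\ln(2n)\le3\ln n.
\end{equation}
The next lemma is the central step.

\begin{lemma}\label{lem-contract}
Let the shapes in $\vec\tau$ have depth at most $T$. With probability $1-o(1)$, a random configuration satisfies
\begin{equation}\label{eq-contract}
\sum_iD(z_i^*)\le0.98\sum_iD(z_i)+O(\log\log n).
\end{equation}
\end{lemma}

\begin{proof}
Fix a configuration that satisfies \eqref{eq-pointwise} for all choices of sets, and fix $m$. Draw independent uniform signs $\sigma_1,\dots,\sigma_j$. Let $A_i$ be the set of left leaves in an independent split of $\tau_i$ at height $m+\sigma_i$. Then $A_i^*$ is distributed as the set of left leaves in a split of $\tau_i^*$ at height $m$, and it is independent of $\sigma_i$.

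Bound the $i$th maximum in \eqref{eq-pointwise} from below by its second entry when $\sigma_i=1$, and by its first entry when $\sigma_i=-1$. Taking expectations,
\[
\frac12\sum_iL_m(z_i^*)+\frac12\sum_iL_{m-1}(z_i)\le\frac35\sum_i\big(L_{m+1}(z_i)+L_{m-1}(z_i)\big)+O(\log\log n).
\]
Rearranging gives the first inequality below. The same argument with right leaves, and with the roles of the two signs exchanged, gives the second.
\begin{align*}
\sum_iL_m(z_i^*)&\le\frac65\sum_iL_{m+1}(z_i)+\frac15\sum_iL_{m-1}(z_i)+O(\log\log n),\\
\sum_iR_m(z_i^*)&\le\frac65\sum_iR_{m-1}(z_i)+\frac15\sum_iR_{m+1}(z_i)+O(\log\log n).
\end{align*}
Multiply the first by $\lambda^m$ and sum over $m\le T+1$. Multiply the second by $\lambda^{-m}$ and sum over $m\ge-T$. The left sides vanish for all other $m$, and the error terms form convergent geometric series. Since all $L_m$ and $R_m$ are nonnegative, we obtain \eqref{eq-contract} with the factor
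$\frac{6}{5\lambda}+\frac\lambda5=0.48+0.5=0.98$.
\end{proof}

\subsection{Growing the Trees}

Fix symbols $c_1,\dots,c_j\in\Sigma$, a constant $\beta\in(0,1)$, and a pseudo-expectation $\pE$ of level at least $n^\beta$. Put
\[
\Delta=n^{\beta/7},\qquad N=\lceil\Delta^2\ln^2n\rceil.
\]
We attach to each tree $z$ a function $X_z$ of $x\in\Sigma^V$. If $z$ is a leaf of type $i$ carrying the vertex $a$, let
\[
X_z=\one\{x_a=c_i\}-\pP[x_a=c_i].
\]
If $z$ has subtrees $(z_h)_{h\ne i}$, let
\[
Y_z=\prod_{h\ne i}X_{z_h},\qquad X_z=\tfrac12\big(Y_z-\pE[Y_z]\big).
\]
By induction, $X_z$ takes values in $[-1,1]$, depends only on the values of $x$ at the leaves of $z$, and satisfies $\pE[X_z]=0$. The last property shows that in any configuration, for every $i$,
\begin{equation}\label{eq-pair}
\pE\Big[\prod_{h=1}^jX_{z_h}\Big]=\pE[X_{z_i}Y_{z_i^*}]=2\,\pE[X_{z_i}X_{z_i^*}].
\end{equation}
The correlation carried by configurations of potential at most $b$ is
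\[
\Cor(\vec\tau,b)=\E\left[\one\Big\{\sum_iD(z_i)\le b\Big\}\cdot\Big|\pE\prod_iX_{z_i}\Big|\right],
\]
where the expectation is over a random configuration for $\vec\tau$. We show that $b$ can be lowered while keeping this quantity bounded below.

\begin{lemma}\label{lem-grow}
Fix $\rho\in(0,1]$ and let $n$ be large. Suppose that the shapes in $\vec\tau$ have depth at most $T$, that $b\ge\ln\Delta$, and that $\Cor(\vec\tau,b)\ge\rho$. Put $b'=(1-\frac1{100k})b$. Then
\[
\Cor(\vec\tau\,',b')\ge\frac{\rho^2}{8k^2}
\]
for some $\vec\tau\,'$ that either equals $\vec\tau$ or is obtained from it by replacing one $\tau_i$ with $\tau_i^*$.
\end{lemma}

\begin{proof}
Let $\mathcal E_0$ be the event $\sum_hD(z_h)\le b'$. For $i\in[j]$, let $\mathcal E_i$ be the event that
\[
\sum_hD(z_h)\le b\quad\text{and}\quad D(z_i^*)\le D(z_i)-(b-b').
\]
Suppose that \eqref{eq-contract} holds and $b'<\sum_hD(z_h)\le b$. Since $b=\Omega(\log n)$,
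\[
\sum_i\big(D(z_i)-D(z_i^*)\big)\ge0.02\,b'-O(\log\log n)\ge b/100\ge j(b-b'),
\]
so $\mathcal E_i$ holds for some $i\in[j]$. By Lemma~\ref{lem-contract}, the events $\mathcal E_0,\dots,\mathcal E_j$ therefore cover the event $\sum_hD(z_h)\le b$ up to probability $o(1)$. Hence for some $i\in\{0,\dots,j\}$,
\[
\E\Big[\one\{\mathcal E_i\}\Big|\pE\prod_hX_{z_h}\Big|\Big]\ge\frac{\rho-o(1)}{k+1}\ge\frac\rho{2k}.
\]
If $i=0$, take $\vec\tau\,'=\vec\tau$.

Otherwise write $z=z_i$ and $w=z_i^*$. The pair $(z,w)$ determines the configuration, so we may write $\mathcal E_i(z,w)$. Define
\[
\Phi_z=\E_{w}\Big[\one\{\mathcal E_i(z,w)\}\cdot\mathrm{sign}\big(\pE[X_zX_w]\big)\cdot X_w\Big],
\]
where $w$ is a random $\tau_i^*$-tree with the same root as $z$. This function of $x$ has degree at most $\ell$. By \eqref{eq-pair}, (P3) and Jensen's inequality,
\[
\frac\rho{4k}\le\E_z\pE[X_z\Phi_z]\le\big(\E_z\pE[\Phi_z^2]\big)^{1/2}.
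\]
Expand the square using two independent $\tau_i^*$-trees $w,w'$ with the same root as $z$. This gives
\begin{equation}\label{eq-cs}
\frac{\rho^2}{16k^2}\le\E_{z,w,w'}\Big[\one\{\mathcal E_i(z,w)\}\,\one\{\mathcal E_i(z,w')\}\,\big|\pE[X_wX_{w'}]\big|\Big].
\end{equation}

Let $\vec\tau\,'$ be $\vec\tau$ with $\tau_i$ replaced by $\tau_i^*$. The subtrees $(z_h)_{h\ne i}$ of $w$, together with $w'$ as the $i$th tree, form a random configuration for $\vec\tau\,'$. When both events in \eqref{eq-cs} hold, its total potential is
\[
\sum_{h\ne i}D(z_h)+D(w')\le\big(b-D(z)\big)+\big(D(z)-(b-b')\big)=b'.
\]
Applying \eqref{eq-pair} to this configuration shows that the right side of \eqref{eq-cs} is at most $\frac12\Cor(\vec\tau\,',b')$.
\end{proof}

\subsection{The Two-Query Bound}\label{sec-twoquery}

For a shape $\tau$, let $\cW_\tau$ be the distribution of the tuple of vertices at the leaves of a random $\tau$-tree. Once the potential is small, correlation inside a configuration forces dependence among independently drawn trees.

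\begin{lemma}\label{lem-twoquery}
Fix $\rho>0$ and let $n$ be large. Suppose that the shapes in $\vec\tau$ have depth at most $T$ and that $\Cor(\vec\tau,\ln\Delta)\ge\rho$. Then
\[
\Dep_N(\pE,\cW_{\tau_1^*})\ge\frac{\rho}{4(2|\Sigma|)^\ell\,\Delta}.
\]
\end{lemma}

\begin{proof}
Write $z=z_1$, $w=z_1^*$ and $a=a_1$. If $D(z)\le\ln\Delta$, then $L_0(z)+R_0(z)\le\ln\Delta$. In that case some partition $(A,A')$ of the leaves of $\tau_1$ has $\iota_A(z)\le\ln\Delta$ and $\iota_{A'}(z)\le\ln\Delta$.

For a given partition put $y=z[A]$ and $y'=z[A']$. Let $\mathcal G(a,y,y')$ be the event that $r_A(a,y)\le\Delta$ and $r_{A'}(a,y')\le\Delta$. The function $X_z$ is a linear combination, with coefficients in $[-1,1]$, of the products $\one\{x_y=s\}\one\{x_{y'}=s'\}$. There are at most $2^\ell$ partitions, and at most $|\Sigma|^\ell$ pairs $(s,s')$ for each. By \eqref{eq-pair} we can fix $A,A',s,s'$ such that
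\begin{equation}\label{eq-fixed}
\E\Big[\one\{\mathcal G(a,y,y')\}\cdot\big|\pE[X_w\one\{x_y=s\}\one\{x_{y'}=s'\}]\big|\Big]\ge\rho_1:=\frac\rho{2(2|\Sigma|)^\ell}.
\end{equation}

Define vectors of functions, indexed by the supports of $y$ and $y'$, by
\[
u_y=\sqrt{\Pr[y]}\,\one\{x_y=s\},\qquad v_{y'}=\sqrt{\Pr[y']}\,\one\{x_{y'}=s'\}.
\]
Then $\pE\|u\|^2\le1$ and $\pE\|v\|^2\le1$. For each $\tau_1^*$-tree $w$, with root $a$, define the matrix
\[
P_w(y,y')=\pm\,\one\{\mathcal G(a,y,y')\}\,\frac{\Pr[y,y'\mid a]}{\sqrt{\Pr[y]\Pr[y']}},
\]
where the sign is that of the pseudo-expectation in \eqref{eq-fixed}. Since $z$ and $w$ are independent given $a$, inequality \eqref{eq-fixed} says that
\begin{equation}\label{eq-matrix}
\E_w\pE\big[X_w\langle u,P_wv\rangle\big]\ge\rho_1.
\end{equation}
The matrices have at most $n^\ell$ rows and columns. They also satisfy $\|P_w\|\le\Delta$. Indeed, for real vectors $f,g$, the Cauchy--Schwarz inequality with weights $\one\{\mathcal G\}\Pr[y,y'\mid a]$ gives
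\[
\langle f,P_wg\rangle^2\le\Big(\sum_{y:\,r_A(a,y)\le\Delta}r_A(a,y)f_y^2\Big)\Big(\sum_{y':\,r_{A'}(a,y')\le\Delta}r_{A'}(a,y')g_{y'}^2\Big)\le\Delta^2\|f\|^2\|g\|^2.
\]

Now draw $\tau_1^*$-trees $w_1,\dots,w_N$ independently, with independent roots. The matrix
\[
B=\frac1N\sum_{l=1}^NX_{w_l}P_{w_l}
\]
is a function of the values $\xi$ that $x$ takes at the leaves of these trees, and always has norm at most $\Delta$. There are at most $N\ell=o(n^\beta)$ leaves, so we may condition on $\xi$. By (P2) and (P3),
\[
\pE\langle u,Bv\rangle=\E_\xi\pE_\xi\langle u,B(\xi)v\rangle\le\E_\xi\|B(\xi)\|.
\]
Replace the law of $\xi$ by the product of its $N$ marginals, one for each tree. This changes the right side by at most $\Delta$ times the total variation distance between the two laws. Under the product law the $X_{w_l}$ are independent and have mean zero, so Theorem~\ref{thm-khin} applies. Averaging over $w_1,\dots,w_N$ and using \eqref{eq-matrix},
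\[
\rho_1\le2\Delta\sqrt{2\ln(2n^\ell)/N}+\Delta\cdot\Dep_N(\pE,\cW_{\tau_1^*}).
\]
The first term is $O(1/\sqrt{\ln n})$, which is below $\rho_1/2$ for large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-decouple}}

{\bf Choice of Parameters.} Keep $\Delta$ and $N$ as above, and put $M=\lceil N^2\Delta^2\ln n\rceil$. Let $T$ be the least integer with $3k(1-\frac1{100k})^T\le\beta/7$.

For each $S\subseteq[j]$ with $|S|\ge2$, the marginal $\mu_S$ is diffuse and has its own shapes and trees. Let $\cW$ be the concatenation of independent samples from $\cW_\tau$, one for each such $S$ and each shape $\tau$ for $\mu_S$ of depth at most $T+1$. Its length $\ell^*$ is bounded by a constant, so
\[
(M+N)\ell^*=O(n^{6\beta/7}\ln^5n)\le n^\beta.
\]
Lemma~\ref{lem-pin} gives a set $W$ of at most $n^\beta$ vertices with
\begin{equation}\label{eq-dep}
\E_\alpha\Dep_N(\pE_\alpha,\cW)=O\big(1/(\Delta\sqrt{\ln n})\big).
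\end{equation}
Each $\pE_\alpha$ has level at least $n^\beta$.

\medskip\noindent
{\bf Most conditionings decouple.} Call $\alpha$ \emph{exceptional} if $\E_{e\sim\mu}\TV(\pE_\alpha,e)\ge\delta/2$. Fix such an $\alpha$. For $c\in\Sigma^j$ and a tuple $e$, write $p_i=\pP_\alpha[x_{a_i}=c_i]$ and $X_i=\one\{x_{a_i}=c_i\}-p_i$. Then
\[
\pP_\alpha[x_e=c]-\prod_ip_i=\sum_{S\subseteq[j],\,|S|\ge2}\Big(\prod_{i\notin S}p_i\Big)\,\pE_\alpha\Big[\prod_{i\in S}X_i\Big].
\]
So some $c$ and some $S$ with $|S|\ge2$ satisfy
\[
\E_{e\sim\mu}\Big|\pE_\alpha\prod_{i\in S}X_i\Big|\ge\rho_0:=\frac\delta{2(2|\Sigma|)^k}.
\]

Apply the preceding subsections to $\mu_S$, $(c_i)_{i\in S}$ and $\pE_\alpha$. By \eqref{eq-leaf}, the tuple $\vec\tau$ consisting of single leaves has $\Cor(\vec\tau,3k\ln n)\ge\rho_0$. Apply Lemma~\ref{lem-grow} $T$ times. The minimality of $T$ ensures that $b\ge\ln\Delta$ in each application, and each application increases the depth by at most one. We arrive at shapes of depth at most $T$ with $\Cor(\vec\tau,\ln\Delta)\ge\rho_T$, where $\rho_{s+1}=\rho_s^2/(8k^2)$. As $\rho_T$ is a positive constant, Lemma~\ref{lem-twoquery} gives $\Dep_N(\pE_\alpha,\cW)=\Omega(1/\Delta)$.

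By \eqref{eq-dep} and Markov's inequality, $\alpha$ is exceptional with probability $o(1)$. Hence
$\E_\alpha\E_e\TV(\pE_\alpha,e)\le\delta/2+o(1)\le\delta$. \qed

\section{Independent Set in Almost $q$-Colorable $k$-Uniform Hypergraphs}\label{sec-alg}

Let $G=(V,E)$ be $k$-uniform and take $\Sigma=\{0,1,\dots,q\}$, where $0$ marks an uncolored vertex. Let $\bad(x)$ count the hyperedges that are monochromatic in one of the colors $1,\dots,q$.

\begin{definition}
Let $U\subseteq V$ and let $\pE$ have level at least $k$. The pair $(U,\pE)$ is \emph{$(c,\gamma)$-clean} if $\pE[\bad]\le\gamma$ and $\pP[x_v\le c]\le\gamma$ for every $v\in U$.
\end{definition}

In a clean pair, each hyperedge is monochromatic in any given nonzero color with probability at most $\gamma$. This is because every term of $\bad$ has nonnegative pseudo-expectation, by (P1).

\subsection{Eliminating One Color}

\begin{lemma}\label{lem-round}
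For every $\gamma'\in(0,1)$ there are $\gamma,\zeta\in(0,1)$, depending only on $k$ and $\gamma'$, such that the following holds for every $\beta\in(0,1)$ and all large $n$. Let $c\in[q]$, let $(U,\pE)$ be $(c-1,\gamma)$-clean with $\pE$ of level at least $2n^\beta$, and let $1\le t\le|U|$ be an integer. There is a procedure, running in time polynomial in the size of $\pE$, such that at least one of the following holds.
\begin{enumerate}
\item[(a)] The procedure finds an independent set of at least $t/2$ vertices.
\item[(b)] There are a conditioning $x_W=\alpha$ with $|W|\le n^\beta$, and a set $U'\subseteq U$ with $|U'|\ge\zeta|U|/t^6$, such that $(U',\pE_\alpha)$ is $(c,\gamma')$-clean.
\end{enumerate}
The procedure does not depend on $\beta$.
\end{lemma}

\begin{proof}
Put
\[
\eps_j=(\gamma'/16)^j\quad(1\le j\le k),\qquad\gamma=\gamma'\eps_k/12,\qquad\zeta=(\eps_k/4)^{6/5}/(2k)^3.
\]
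Call a set $F\subseteq U$ with $1\le|F|\le k$ \emph{rare} if $\pP[x_v=c\text{ for all }v\in F]\le\eps_{|F|}$. Let $\mathcal F_j$ be the family of inclusion-minimal rare sets of size $j$. Since $\gamma\le\eps_k$, every hyperedge inside $U$ is rare. It therefore contains a member of some $\mathcal F_j$.

\medskip\noindent
{\bf Sparse case.} Suppose that $|\mathcal F_j|\le|U|^jt^{1-j}/(2k)$ for all $j$. Keep each vertex of $U$ independently with probability $t/|U|$. Then delete one vertex from each minimal rare set that was kept entirely. The remaining set is independent in $G$, and its expected size is at least $t-k\cdot t/(2k)=t/2$. The method of conditional expectations makes this deterministic, which gives (a).

\medskip\noindent
{\bf Dense case.} Suppose that $|\mathcal F_j|>|U|^jt^{1-j}/(2k)$ for some $j$. If $j=1$, let $U'$ be the set of rare vertices and let $W=\emptyset$. Then $|U'|>|U|/(2k)$, and $\pP[x_v\le c]\le\gamma+\eps_1\le\gamma'$ for $v\in U'$. So (b) holds.

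Let $j\ge2$. Apply Lemma~\ref{lem-box} to the set of all orderings of members of $\mathcal F_j$. After renaming the coordinates, we obtain a diffuse distribution $\mu$, supported on such orderings, with
\[
|V_1|\ge\Big(\frac{t^{1-j}}{2k}\Big)^{6/j}|U|\ge\frac{|U|}{(2k)^3t^6}.
\]
Let $W$ be given by Theorem~\ref{thm-decouple} for $\mu$ and $\delta=\eps_k$. Draw $\alpha$ and $e=(a_1,\dots,a_j)\sim\mu$ independently, and put
\[
p=\pP_\alpha[x_{a_1}=c],\qquad\pi=\prod_{i=2}^j\pP_\alpha[x_{a_i}=c].
\]
The set $\{a_1,\dots,a_j\}$ is rare, and by minimality $\{a_2,\dots,a_j\}$ is not. So (P2) and Theorem~\ref{thm-decouple} give
\[
\E[p\pi]\le\eps_j+\delta\le2\eps_j,\qquad\E[\pi]\ge\eps_{j-1}-\delta\ge\eps_{j-1}-\eps_j.
\]
Since $0\le\pi\le1$,
\[
\Pr[p\le\gamma'/2]\ge\E[\pi]-\frac2{\gamma'}\E[p\pi]\ge\eps_{j-1}\Big(1-\frac1{16}-\frac14\Big)\ge\frac{\eps_k}2.
\]
By cleanness and Markov's inequality,
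\[
\Pr\big[\pP_\alpha[x_{a_1}\le c-1]>\gamma'/2\big]+\Pr\big[\pE_\alpha[\bad]>\gamma'\big]\le\frac{3\gamma}{\gamma'}=\frac{\eps_k}4.
\]
Thus, with probability at least $\eps_k/4$, both $\pP_\alpha[x_{a_1}\le c]\le\gamma'$ and $\pE_\alpha[\bad]\le\gamma'$ hold. We can therefore fix an $\alpha$ with $\pE_\alpha[\bad]\le\gamma'$ for which the set
\[
U'=\{v\in V_1:\ \pP_\alpha[x_v\le c]\le\gamma'\}
\]
has $\mu_1(U')\ge\eps_k/4$. Since $\mu$ is diffuse, $\mu_1(U')\le(|U'|/|V_1|)^{5/6}$. Hence $|U'|\ge(\eps_k/4)^{6/5}|V_1|\ge\zeta|U|/t^6$, and (b) holds.
\end{proof}

\subsection{The Algorithm}

{\bf Setting the Parameters.} Put $\gamma_{q-1}=1/(k+2)$. For $c=q-1,\dots,1$, let $\gamma_{c-1}$ and $\zeta_c$ be the constants that Lemma~\ref{lem-round} gives for $\gamma'=\gamma_c$. Set
\[
\eps=\gamma_0/4,\qquad\kappa=\tfrac12\zeta_1\cdots\zeta_{q-1},\qquad t=\lfloor n^{1/(6q-5)}\rfloor.
\]
The constants $\eps$ and $\kappa$ depend only on $k$ and $q$. For an integer $d\ge k$, the procedure {\sc Find}$(d)$ is as follows.
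\begin{enumerate}
\item Let $f(x)=\bad(x)+|\{v:x_v=0\}|/n$. Use (P4) to compute a pseudo-expectation $\pE$ of level $qd$ with $\pE[f]\le\min_xf(x)+\eps$. Let $U=\{v:\pP[x_v=0]\le4\eps\}$.
\item For $c=1,\dots,q-1$, do the following.
\begin{enumerate}
\item Run the procedure of Lemma~\ref{lem-round} with $\gamma'=\gamma_c$. If it finds an independent set of at least $t/2$ vertices, output that set and stop.
\item Otherwise, go through all conditionings $x_W=\alpha$ with $|W|\le d$ and $\pE_\alpha[\bad]\le\gamma_c$. Choose one for which $U'=\{v\in U:\pP_\alpha[x_v\le c]\le\gamma_c\}$ is largest. Replace $(U,\pE)$ by $(U',\pE_\alpha)$.
\end{enumerate}
\item If $U$ is independent and $|U|\ge\kappa t$, output $U$.
\end{enumerate}
The procedure \emph{fails} if a step cannot be carried out or if nothing is output. It runs in time $n^{O(d)}$, and any set it outputs is independent and has at least $\kappa t$ vertices. Diffuse distributions and trees appear only in the analysis.

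\begin{lemma}\label{lem-find}
Fix $\beta\in(0,1)$ and let $n$ be large. If $G$ is $\eps$-almost $q$-colorable, then {\sc Find}$(\lceil n^\beta\rceil)$ does not fail.
\end{lemma}

\begin{proof}
The promise gives $\min f\le\eps$, so $\pE[f]\le2\eps$. After Step 1, therefore, $|U|\ge n/2$ and $(U,\pE)$ is $(0,\gamma_0)$-clean.

Suppose that at the start of round $c\le q-1$ the pair is $(c-1,\gamma_{c-1})$-clean and
\[
|U|\ge\tfrac12\zeta_1\cdots\zeta_{c-1}\,n/t^{6(c-1)}.
\]
Then $|U|=\Omega(t^7)$, so $|U|\ge t$. The level is at least $(q-c+1)d\ge2n^\beta$. By Lemma~\ref{lem-round}, either the procedure stops with an output in this round, or the same two statements hold with $c+1$ in place of $c$.

If all rounds are completed, then $|U|\ge\kappa n/t^{6(q-1)}\ge\kappa t$, and $\pP[x_v=q]\ge1-1/(k+2)$ for every $v\in U$. A hyperedge inside $U$ would be monochromatic in color $q$ with probability at least $2/(k+2)$. This contradicts $\pE[\bad]\le1/(k+2)$, so $U$ is independent.
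\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorems \ref{thm-two} and \ref{thm-general}]
Run {\sc Find}$(d)$ for $d=k,k+1,\dots$ until it succeeds, switching to exhaustive search if $d$ reaches $n$. By Lemma~\ref{lem-find}, for every fixed $\beta>0$ and all large $n$, this stops with $d\le\lceil n^\beta\rceil$. The running time is thus $2^{n^{o(1)}}$. The output is an independent set of $\Omega(n^a)$ vertices, where $a=1/(6q-5)$.

If $G$ is $q$-colorable, then so is every induced subhypergraph. Repeatedly find an independent set, give it a new color, and remove it. Going from $m$ remaining vertices to at most $m/2$ uses $O(m^{1-a})$ colors. Summing the geometric series gives $O(n^{1-a})$ colors in total. For $q=2$ this is $O(n^{6/7})$.
\end{proof}

\begin{proof}[Proof of the gap version and of Corollary~\ref{cor-barrier}]
Fix $\beta\in(0,1)$ and run {\sc Find}$(\lceil n^{\beta/2}\rceil)$. This takes time $2^{O(n^\beta)}$ on every input. For large $n$ it succeeds in the YES Case. It fails in the NO Case, since $\kappa t>n^{1-\theta}$. Using the same procedure in the coloring loop produces, in time $2^{O(n^\beta)}$, a coloring with at most $n^\theta$ colors of any large $q$-colorable input.

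A polynomial-time reduction maps inputs of length $m$ to hypergraphs with at most $m^C$ vertices, for some constant $C$. NP-hardness of either problem would therefore put each language in NP in time $2^{O(m^{C\beta})}$ for every $\beta>0$.
\end{proof}

\appendix

\section{Proof of the Conditioning Lemma}\label{sec-app}

We prove Lemma~\ref{lem-pin} by the entropy argument of \cite{RT12}. Draw $w_1,\dots,w_{M+N}$ independently from $\cW$. By (P1), for each outcome the tuples $x_{w_1},\dots,x_{w_{M+N}}$ have a joint law. For $0\le p<M+N$, let
\[
h_p=\E_{w_1,\dots,w_{p+1}}H\big(x_{w_{p+1}}\mid x_{w_1},\dots,x_{w_p}\big),
\]
where $H$ is Shannon entropy with natural logarithms. Conditioning does not increase entropy, and the $w_i$ are exchangeable. Hence $\ell\ln|\Sigma|\ge h_0\ge h_1\ge\dots\ge0$.

Fix $p<M$ and condition on $x_{w_1},\dots,x_{w_p}$. Consider the relative entropy of the joint law of $x_{w_{p+1}},\dots,x_{w_{p+N}}$ with respect to the product of its $N$ marginals. By the chain rule, its expectation is
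\[
Nh_p-\sum_{i=0}^{N-1}h_{p+i}\le N(h_p-h_{p+N}).
\]
Summed over $0\le p<M$, the right side is at most $N^2h_0$. So there are $p<M$ and fixed tuples $w_1,\dots,w_p$ for which the expected relative entropy is at most $N^2\ell\ln|\Sigma|/M$. Let $W$ be the set of vertices in these tuples. The lemma follows from the inequalities of Pinsker and Jensen. \qed

\end{document}
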